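\documentclass[12pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{{\bf P}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\EE}{{\bf E}}
\newcommand{\no}{\noindent}
\def\eps{\varepsilon}
\def\sem{\setminus}
\def\til{\widetilde}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf Convergence of Smooth Flow Lines to SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for all sufficiently small $\kappa>0$, the integral curves of $e^{ih/\chi}$, where $h$ is a mollified Gaussian free field and $\chi=2/\sqrt\kappa-\sqrt\kappa/2$, converge in probability to the SLE$_\kappa$ flow lines of imaginary geometry.
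\end{abstract}

\section{Introduction}

Schramm (\cite{Sch}) defined SLE$_\kappa$ by growing a curve from one of its ends, and this definition hides most of the symmetries of the curve. Zhan (\cite{Zhan}) proved reversibility for $\kappa\le4$ by coupling two Loewner chains. His paper also records Sheffield's proposal that the symmetry should come from the Gaussian free field (GFF). The picture that grew out of this proposal is that, for $\kappa<4$, SLE$_\kappa$ is an integral curve of the vector field $e^{ih/\chi}$, where $h$ is a GFF. An integral curve can of course be followed in either direction.

The picture became a theory in the work of Dub\'edat, Miller and Sheffield (\cite{Dub}, \cite{She}, \cite{IG1}, \cite{IG4}), which led among other things to reversibility for $\kappa\in(4,8)$ (\cite{IG3}). But no differential equation is solved in that theory. Since $h$ is a distribution, a flow line is defined through the conditional law of $h$ given the curve. It is a basic conjecture of the subject (see \cite{She} and \cite{IG1}) that if $h$ is first smoothed, then the true integral curves converge to these flow lines. The closest results concern $\kappa=4$, where flow lines become level lines. Schramm and Sheffield (\cite{SS1}, \cite{SS2}) proved convergence of the level lines of the discrete GFF, and \cite{ALS} treats metric graphs. We know of no convergence result for $\kappa<4$.

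In this paper we prove the conjecture for every smooth, radial, compactly supported mollifier and all $\kappa\le\kappa_0$, where $\kappa_0>0$ depends on the mollifier. We do not reach the whole interval $(0,4)$, and our $\kappa_0$ is not explicit.

The obstacle is to find the mean of the field on the two sides of an integral curve. For level lines this is the height gap lemma of \cite{SS1}. We avoid such a lemma by using the flow lines of $h$ as barriers. Call $\beta>0$ a barrier angle if, in the limit, the integral curves cannot cross a flow line of angle $\beta$ from right to left. We want to show that arbitrarily small $\beta$ have this property.

A first estimate shows that, when $\kappa$ is small, all angles in $[\pi/8,\pi/2]$ are barrier angles. Suppose the barrier property stops at some $b>0$. Flow lines of angles $b$ and $-b$ can cross each other, while two integral curves cannot. By reflection symmetry, there is therefore a positive chance that flow lines of angle $b$ run through a given rectangle and no integral curve does. Near a boundary whose values are critical for flow lines of angle $b$, the chance that such a line gets from distance $s$ to distance $1$ is of order $s$. The rectangles just described stop the integral curves at a positive fraction of the scales, so for them the chance is at most $s^{1+c}$. This gain survives a small change of the boundary values. So the barrier property extends below $b$, which is a contradiction.

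The plan of proving a rough comparison and then showing that its best constant can be improved is modelled on \cite{GM}. Gaining an exponent from local modifications is in the spirit of \cite{AG}. The decomposition in Lemma \ref{sparse} goes back to G\'acs; we follow \cite{DRS}.

The paper is arranged as follows. Section \ref{prelim} collects the facts that we use and states the theorem. Section \ref{straight} shows that integral curves are nearly straight when $\chi$ is large. Barriers are introduced in Section \ref{barrier}, and the stopping rectangles in Section \ref{gates}. In Section \ref{improve} we improve the barrier angle, and in Section \ref{conv} we prove the theorem.

\section{Leaves and Flow Lines}\label{prelim}

We normalize the GFF so that its covariance is $-\log|z-w|+O(1)$ near the diagonal. For $\kappa\in(0,4)$ let
$$\chi=\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2,\qquad \lambda=\frac\pi{\sqrt\kappa},\qquad \lambda'=\lambda-\frac{\pi\chi}2 .$$
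Fix a smooth radial probability density $\varphi$ supported in the unit disc. Let $h_\eps$ be the convolution of $h$ with $\eps^{-2}\varphi(\cdot/\eps)$. A {\it leaf of angle} $\theta$ is a solution of
$$\eta'(t)=i\exp\big(i(h_\eps(\eta(t))/\chi+\theta)\big).$$
The factor $i$ follows the convention of \cite{IG1} that the zero field points north. A {\it leaf} is a leaf of angle $0$.

Leaves are simple and leave every compact set. Two leaves that meet are parts of one leaf. Mollification preserves harmonic functions. Leaves are covariant under translations, under scalings (with $\eps$ scaled too), under rotations (with $\chi$ times the angle added to $h$), and under the reflection
\begin{equation}\label{refl} h(z)\mapsto -h(-\bar z).\end{equation}
They are not conformally covariant.

The term {\it flow line} always refers to the curves of \cite{IG1} and \cite{IG4}. A flow line of angle $\theta$ is a flow line of $h+\theta\chi$. The reflection (\ref{refl}) changes $\theta$ to $-\theta$. A {\it chart} is a conformal map $f$ from $\HH$ onto a domain, and {\it the field in the chart} is $h\circ f-\chi\arg f'$. We often describe leaves by their preimages under $f$, and call the imaginary part the {\it height}. The mollification is always done in $f(\HH)$. We use the following facts.

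\vskip2mm\no{\bf (F1)} (\cite{IG1}, Theorems 1.1 and 1.2; \cite{IG4}, Theorems 1.1 and 1.2.) Flow lines, from boundary or interior points, are covariant under changes of chart and are locally determined by the field. Given finitely many flow lines up to stopping times, the field is a GFF in their complement. In a chart that sends a real interval to the left side of a flow line of angle $\theta$, its boundary value on that interval is $-\lambda-\theta\chi$ modulo $2\pi\chi$.

\vskip2mm\no{\bf (F2)} (\cite{IG1}.) Suppose the boundary values on $\R$ are $-\lambda(1+\rho^L)$ on $(-\infty,-Y)$, $-\lambda$ on $(-Y,0)$, $\lambda$ on $(0,X)$, and $\lambda(1+\rho^R)$ on $(X,\infty)$, with $\rho^L,\rho^R>-2$. Then the flow line from $0$ is an SLE$_\kappa(\rho^L;\rho^R)$ with force points $-Y$ and $X$. It is continuous and transient. It hits a side of the boundary if and only if the corresponding $\rho$ is less than $\kappa/2-2$.

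\vskip2mm\no{\bf (F3)} (\cite{IG1}, Theorem 1.5; \cite{IG4}, Theorems 1.7 and 1.9.) Let $\gamma_j$ have angle $\theta_j$ and start from $x_j\in\R$, with $x_1>x_2$. If $\theta_1<\theta_2$, then $\gamma_1$ stays to the right of $\gamma_2$. If $0<\theta_1-\theta_2<\pi$, then $\gamma_1$ crosses $\gamma_2$ when they first meet and never crosses back. Lines from interior points obey the same rules, with the difference of angles corrected by the windings at the meeting point. They merge if the corrected difference is $0$, and two lines cross at most once. In the whole plane, lines of equal angle merge almost surely.

\vskip2mm\no{\bf (F4)} ({\it Steering}; \cite{MW}, Lemmas 2.3--2.5, and \cite{IG4}, Section 3.) Condition on finitely many pieces of flow lines and on the field in a closed set. Take a simple path in the complement, starting at an interior point or at the tip of a flow line. With positive probability, the flow line from there stays in a given neighbourhood of the path until it is near its end. Suppose the path ends on the boundary or on another flow line, at a place where (F2) or (F3) allows a hit. Then with positive probability the hit occurs near that end.

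\vskip2mm\no{\bf (F5)} ({\it Absolute continuity}; see \cite{IG1}, Section 3.) Suppose the domains of two GFFs agree in a neighbourhood of a compact set $V$, which may meet the boundary. Suppose their means differ there by a bounded harmonic function that vanishes on the boundary, plus a smooth function supported away from the boundary. Then their restrictions to $V$ have equivalent laws. The equivalence is uniform: an event of probability at least $c$ for one law has probability at least $c'$ for the other. Here $c'>0$ depends only on $c$, the neighbourhood, and the bounds on the two functions.

\vskip2mm\no{\bf (F6)} Scaling is ergodic for the whole-plane GFF modulo $2\pi\chi$, and for the GFF on $\HH$ with constant boundary values. So an event of positive probability almost surely occurs at arbitrarily small scales.

\vskip2mm We also need a decoupling inequality.

\begin{Lemma}\label{decouple}
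Let $h$ be a GFF, with deterministic mean, on an open subset of $\HH$. Let $\theta_j:\HH\to[0,1]$ satisfy $|\nabla\theta_j(z)|\le C_0/\Imm z$, and suppose no point lies in more than $C_0$ of their supports. If the event $E_j$ is determined by $h$ on $\{\theta_j=1\}$, then
$$\PP\Big[\bigcap_jE_j\Big]\le\prod_j\PP[E_j]^{1/p_0},$$
where $p_0$ depends only on $C_0$.
\end{Lemma}
{\bf Proof.} By \cite{CDP}, if the covariance of a Gaussian vector $(X_j)$ is at most $p_0$ times its block diagonal part, then $\EE\prod F_j(X_j)\le\prod\|F_j(X_j)\|_{p_0}$ for all $F_j\ge0$. Let $u_j$ be test functions supported in $\{\theta_j=1\}$, and let $\sigma_j^2$ be the variance of $(h,u_j)$. For $F$ in the Cameron--Martin space,
$$\sum_j(F,u_j)=\sum_j(\theta_jF,u_j)\le\Big(\sum_j\|\theta_jF\|_\nabla^2\Big)^{1/2}\Big(\sum_j\sigma_j^2\Big)^{1/2}.$$
Hardy's inequality $\int F^2/(\Imm z)^2\le4\int|\nabla F|^2$ gives $\sum\|\theta_jF\|_\nabla^2\le p_0\|F\|_\nabla^2$. So the variance of $\sum(h,u_j)$ is at most $p_0\sum\sigma_j^2$. The lemma follows by finite-dimensional approximation. $\Box$

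\vskip3mm We measure the distance between two curves by the uniform distance, minimized over increasing reparametrizations. Our main result is the following.

\begin{Theorem}\label{main}
There is $\kappa_0=\kappa_0(\varphi)>0$ such that the following holds for $\kappa\in(0,\kappa_0]$. Let $h$ be a whole-plane GFF modulo $2\pi\chi$, and let $z\in\C$ and $\theta\in\R$. Let $\eta_\eps$ be the leaf, and $\gamma$ the flow line, of angle $\theta$ started from $z$. Then $\eta_\eps\to\gamma$ in probability as $\eps\to0$. That is, for every $T$ there are random times $T_\eps$ such that the distance between $\eta_\eps|_{[0,T_\eps]}$ and $\gamma|_{[0,T]}$ tends to $0$ in probability.
\end{Theorem}

The limit is a whole-plane SLE$_\kappa(2-\kappa)$. A leaf run backwards is a leaf of angle $\pi$. So the complete leaf through $z$ converges to the union of the flow lines of angles $0$ and $\pi$.

\section{Straightness of Leaves}\label{straight}

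Constants in this section do not depend on $\chi$ or $\eps$. The first lemma says that harmonic measure cannot concentrate on a sparse random set, even if the domain is chosen after seeing the set.

Fix a square $Q$. Call a probability measure $\omega$ {\it admissible} if
\begin{equation}\label{adm}
\omega(B(z,r))\le C_0(r/R)^{1/2}\,\omega(B(z,R)),\qquad z\in Q,\quad r\le R\le1 .
\end{equation}
The harmonic measure of a connected unbounded closed set, seen from a point at distance at least $2$ from $Q$, is admissible. Indeed, a Brownian motion that reaches $B(z,R/2)$ goes on to $B(z,r)$ without being stopped with probability $O((r/R)^{1/2})$, by the Beurling estimate. If the set meets $B(z,r)$ and $r\le R/4$, that Brownian motion is stopped in $B(z,R)$ with probability bounded below.

\begin{Lemma}\label{sparse}
Let $S\subset\eps\Z^2\cap Q$ be a random set with $\PP[z\in S]\le p$ for all $z$. Suppose its restrictions to two sets at distance more than $r_0=C_0\eps\le1$ are independent. Then
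$$\EE\sup_\omega\,\omega\Big(\bigcup_{z\in S}B(z,\eps)\Big)\le Cp^c,$$
where the supremum is over admissible measures.
\end{Lemma}
{\bf Proof.} We may assume that $p$ is small. Let $\ell=p^{-c_1}$, with $c_1$ a small constant, and let $r_{k+1}=4^k\ell r_k$. Let $S_0=S$ and
$$S_{k+1}=\{z\in S_k:\ 4r_k<|z-z'|\le r_{k+1}\mbox{ for some }z'\in S_k\}.$$
The event $\{z\in S_k\}$ depends on $S$ only within distance $5r_k/4$ of $z$. So $p_k=\sup_z\PP[z\in S_k]$ satisfies
$$p_{k+1}\le C(r_{k+1}/\eps)^2p_k^2\le\ell^{C(k+1)^2}p_k^2 .$$
Hence $p_k\le(\ell^Cp)^{2^k}\le p^{2^{k-1}}$ if $c_1$ is small.

Two points of $S_k\sem S_{k+1}$ are either within $4r_k$ of each other or more than $r_{k+1}$ apart. So the $\eps$-neighbourhood of this set is covered by balls of radius $5r_k$ whose centres are $r_{k+1}$-separated. If $r_{k+1}\le1$, then by (\ref{adm}) their total mass is at most $C(4^k\ell)^{-1/2}$. These bounds sum to $C\ell^{-1/2}$. For the last $k$ with $r_k\le1$ we have
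$$\PP[S_k\ne\emptyset]\le C\eps^{-2}p_k\le C(r_{k+1}/\eps)^2p_k\le p^{1/4},$$
again if $c_1$ is small. $\Box$

\begin{Lemma}\label{flat}
Let $h$ be a zero-boundary GFF on $\HH$, extended by $0$, and let $\tau\in(0,1)$. Consider the leaf that comes from $-i\infty$ along the imaginary axis. The probability that it leaves $(-\tau,\tau)\times(-\infty,3)$ through the top tends to $1$ as $\chi\to\infty$, uniformly in small $\eps$.
\end{Lemma}
{\bf Proof.} The field $h_\eps$ vanishes on $\{\Imm z\le-\eps\}$, so the leaf crosses the line $\Imm z=-\eps$ only once. Let $\eta$ be its part from $-i\eps$ to the exit, and let $O=\{\Imm z>-\eps\}\sem\eta$. For $w\in O$, let $\omega_w$ be harmonic measure in $O$, and put
$$\Theta(w)=\chi^{-1}\int h_\eps\,d\omega_w .$$
The boundary values of $\Theta$ are $0$ on the line, and on $\eta$ they are the angle from the vertical to the tangent. We first show that
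\begin{equation}\label{theta}
\EE|\Theta(w)|\le C/\chi,\qquad w\in B(10i,1).
\end{equation}

Let $m(z)=\EE[h_\eps(z)|\eta]$. This function is smooth, tends to $0$ at $\infty$, and equals $h_\eps$ on $\partial O$. Since $\eta$ is determined by the field in a fixed box far from $w$, we have $\EE\,m(w)^2\le C$. Green's formula gives
\begin{equation}\label{green}
|\chi\Theta(w)-m(w)|\le C\int_OG_O(w,z)\,|\Delta m(z)|\,dz .
\end{equation}
We split the integral into three parts.

On the strip $|\Imm z|\le\eps$ we have $G_O(w,z)\le C\eps/(1+|z|^2)$ and $\EE|\Delta m(z)|\le C\eps^{-2}$. So this part has bounded expectation.

If $\Imm z>\eps$, then $\Delta h_\eps(z)$ is the field tested against the Laplacian of a function supported in $\overline{B}(z,\eps)$. It is therefore centred and independent of the field outside that ball. On the event $\dist(z,\eta)>2\eps$, both this event and the curve $\eta$ are determined by the field outside the ball. So $\Delta m(z)=0$ there.

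For the remaining part, let $Z(u)$ be the supremum of $\eps^2|\Delta h_\eps|$ over $B(u,20\eps)\cap\{\Imm z>\eps\}$. For $u\in\eta$,
$$\int_{B(u,4\eps)}G_O(w,z)\,dz\le C\eps^2\,\omega_w(B(u,8\eps)).$$
This holds because a Brownian motion that enters $B(u,4\eps)$ spends expected time $O(\eps^2)$ there, and has a chance bounded below of being stopped in $B(u,8\eps)$. So the remaining part has expectation at most $C\,\EE\int_\eta Z\,d\omega_w$. The variables $Z$ have uniform Gaussian tails and range of dependence $O(\eps)$. Apply Lemma \ref{sparse} to the lattice points near which $Z>t$. We get $\EE\,\omega_w(\eta\cap\{Z>t\})\le Ce^{-ct^2}$, and integrating in $t$ proves (\ref{theta}).

Let $f$ map $\HH$ onto $O$, with $f(\zeta)\sim\zeta$ at $\infty$ and with $0$ sent to the tip. Let $a<0<a'$ be the preimages of the base of $\eta$. Comparing boundary values, we find
$$\Theta(f(\zeta))=\arg\frac{f'(\zeta)\sqrt{(\zeta-a)(\zeta-a')}}{\zeta}.$$
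Suppose the lemma fails. By (\ref{theta}) there is then a sequence of such slits, all leaving through the sides, with $\int_{B(10i,1)}|\Theta|\to0$. Their diameters are bounded above and below. Along a subsequence, the maps $f$, translated vertically and extended by reflection, converge outside an interval $[a,a']$. The limit satisfies $f'(\zeta)=\zeta/\sqrt{(\zeta-a)(\zeta-a')}$. It is single-valued near $\infty$, so $a'=-a$, and it maps onto the complement of a vertical segment. Hence the slits eventually lie in any given neighbourhood of that segment. This is impossible, since their horizontal extent is at least $\tau$. $\Box$

\section{Barriers}\label{barrier}

We call $\beta\in(0,\pi/2]$ a {\it barrier angle} if the following holds for every chart and every $R$. If the field in the chart is a GFF with boundary value $-\lambda-\beta\chi$, then
\begin{equation}\label{B}
\lim_{s\to0}\limsup_{\eps\to0}\PP\big[\mbox{a leaf crosses }[-R,R]\times[s,1]\mbox{ from bottom to top}\big]=0 .
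\end{equation}
By (F1), this boundary value is the one seen on the left side of a flow line of angle $\beta$. Rescaling the chart, we may replace the height $1$ by any other. By (F5), it suffices that the boundary value be correct near $[-R,R]$.

\begin{Lemma}\label{initial}
If $\chi$ is large enough, every $\beta\in[\pi/8,\pi/2]$ is a barrier angle.
\end{Lemma}
{\bf Proof.} In $f(\HH)$ the field is $h^0+\chi\arg f'\circ f^{-1}-\lambda-\beta\chi$, where $h^0$ has zero boundary values. So in the chart a leaf has direction $-\beta-\lambda'/\chi+h^0_\eps/\chi$. Let $\alpha=\pi/100$, and assume $\lambda'/\chi<\alpha$. By the distortion theorem there is an absolute constant $\varrho$ such that, on each hyperbolic ball of radius $10\varrho$, $f$ is very close to a similarity and $\arg f'$ oscillates by less than $\alpha/2$.

Fix $z\in\HH$, and let $\theta=\arg f'(z)-\lambda/\chi-\beta$. Take two thin rectangles near $f(z)$, pointing in the directions $\pi/2+\theta\pm\alpha$. Place them so that they cross behind $f(z)$ and bound a sector, which contains the image of a ball of hyperbolic radius $c\varrho$ about $z$ and has hyperbolic length $2\varrho$. Call $z$ {\it good} if each rectangle is traversed lengthwise by a leaf of $h^0$ of the corresponding angle $\theta\pm\alpha$.

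By Lemma \ref{flat}, Euclidean covariance and (F5), $z$ is bad with probability at most $p(\chi)$, where $p(\chi)\to0$ as $\chi\to\infty$. This is uniform in the chart, once $\eps$ is small compared with the rectangles.

At a common point, the direction of a leaf of $h$ lies strictly between those of the two traversing curves. So it can cross them only into the sector. Thus, if a leaf passes within $c\varrho$ of a good point, then by the time it has moved a hyperbolic distance $\varrho$, the logarithm of its height has dropped by at least $c'\varrho$.

Divide $\HH$ into cells of comparable hyperbolic size, much smaller than $c\varrho$ and $c'\varrho$, and mark one point in each. Given a crossing as in (\ref{B}), start with the cell of its initial point. From the last visit to the current cell, follow the leaf for a hyperbolic distance $\varrho$ to find the next cell. This gives a chain of $n\ge c\log(1/s)$ distinct cells.

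A step from a good cell lowers the logarithm of the height by at least $c'\varrho/2$, and no step raises it by more than $2\varrho$. Since the total change is positive, at least $c''n$ of the cells are bad. There are at most $C(R/s)C^n$ chains of length $n$. By Lemma \ref{decouple}, each has that many bad cells with probability at most $2^np(\chi)^{c''n/p_0}$. The constants other than the first $C$ are absolute. So for large $\chi$ the sum over $n$ tends to $0$ with $s$. $\Box$

\vskip3mm From now on $\kappa$ is small enough for Lemma \ref{initial}, and $\kappa\le1$. In particular flow lines are simple. The next lemma says that a leaf can neither move away from the left side of a barrier nor creep along it without touching it.

\begin{Lemma}\label{oneway}
Let $\gamma$ be a flow line whose angle $\beta$ is a barrier angle, run up to a stopping time. Take a chart of a part of its complement in which a neighbourhood of $[-R,R]$ corresponds to the left side of $\gamma$. Let $E$ be the event that some leaf segment in $[-R,R]\times[s_1,1]$ starts at height at most $s$ and has diameter at least $r$. Then for every $r>0$,
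$$\lim_{s\to0}\ \sup_{0<s_1\le s}\ \limsup_{\eps\to0}\PP[E]=0 .$$
The same holds for the right side of a flow line of angle $-\beta$.
\end{Lemma}
{\bf Proof.} Condition on $\gamma$. By (F1) and (F5), we may assume that the boundary value in the chart is $-\lambda-\beta\chi$ everywhere.

First note a consequence of (\ref{B}) and (F1). Along a compact part of any flow line with a barrier angle, away from its endpoints, the probability that a leaf passes from the right side to a definite distance on the left side tends to $0$. Indeed, the piece of the leaf after its last visit to a small height would be a crossing as in (\ref{B}).

We use two kinds of walls. Flow lines of angle $\pi/2$ rise from every boundary point, and have their right side to the east. Flow lines of angle $\beta$ from interior points can come down and hit the boundary, and then have their right side to the west. By (F4) and (F6), there are almost surely arbitrarily small walls of the second kind near every rational boundary point.

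So for small $y$ the following has probability close to $1$: every interval of length $r/4$ near $[-R,R]$ contains the feet of two walls, one of each kind, that reach height $2y$ and have diameter at most $r/10$. A leaf segment of diameter $r$ with heights in $[s_1,y]$ must then cross a wall from right to left, whichever way it moves. This has vanishing probability as $\eps\to0$.

Otherwise the segment rises from height $s$ to height $y$, which is excluded by (\ref{B}). The last assertion follows from (\ref{refl}). $\Box$

\vskip3mm We will use the lemma in the following form.

\vskip2mm\no{\bf Trapping.} Let $O$ be a compact set determined by finitely many flow lines. Suppose that, outside a closed set $D$ (the {\it door}), its outer boundary consists of arcs of these lines that avoid their endpoints. Suppose each arc either has a barrier angle and shows its left side to the outside, or has the negative of a barrier angle and shows its right side. Fix $r>0$. Then the following has probability tending to $1$, as $\eps\to0$ and then $s\to0$:

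\vskip1mm\no {\it Every leaf that goes from the $s$-neighbourhood of $O$ to distance $r$ from $O$ makes its last exit from that neighbourhood within distance $r$ of $D$.}

\vskip1mm To see this, look at the leaf just after the last exit. If it starts near one of the arcs, it is a segment excluded by Lemma \ref{oneway}. If it starts near a corner where two lines cross, it either creeps along one of the two arcs or reaches a definite distance on the forbidden side of one of the lines. Both are excluded. If we consider only leaves that stay above a fixed positive height in some chart, then only the part of $\partial O$ above half that height matters.

\section{Gates}\label{gates}

Fix $b\in(0,\pi/8]$. From now on, constants may depend on $\varphi$, $\kappa$ and $b$, but not on the chart or on $\eps$.

Let $U$ be the unit disc. Choose a closed rectangle $T\subset U$ pointing north-west, which crosses its mirror image $T'$ under $z\mapsto-\bar z$ like the letter X. The short sides of each are to be disjoint from the other. Let $U'$ be a small neighbourhood of $T$.

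Choose two disjoint thin {\it lanes} $T_1$ (on the left) and $T_2$ (on the right). They run lengthwise through the interior of $T$ and extend beyond $U'$ at both ends. Choose $y_j\in T_j\sem\overline{U'}$ near the lower end. Define two events.

\begin{itemize}
\item $N$: no leaf segment contained in $T$ joins its two short sides.
\item $A(\beta_1,\beta_2)$: for $j=1,2$, the flow line of angle $\beta_j$ from $y_j$ stays in $T_j$ until it reaches the upper end, and it has {\it winding zero}.
\end{itemize}
Winding zero means that the boundary values along the line, which a priori are fixed only modulo $2\pi\chi$, are those of a line that has arrived from the south without spiralling.

\begin{Lemma}\label{sym}
Let $h$ be a zero-boundary GFF on $U$. There are $p,\delta_0>0$ such that $\PP[A(\beta_1,\beta_2)\cap N]\ge p$ for all $\beta_1,\beta_2\in[b,b+\delta_0]$ and all small $\eps$.
\end{Lemma}
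{\bf Proof.} Write $A=A(\beta_1,\beta_2)$. Let $A'$ and $N'$ be the images of $A$ and $N$ under (\ref{refl}). So $A'$ concerns lines of angles $-\beta_j$ running through $T'$.

First take $\beta_1=\beta_2=b$. We steer the four lines along their lanes one after another, using (F4). Their windings can be prescribed, since adding a multiple of $2\pi\chi$ near a starting point is an absolutely continuous change. The lines of angle $-b$ reach the lines of angle $b$ from the left, and $0<2b<\pi$. So by (F3) the necessary crossings are allowed. Hence $\PP[A\cap A']>0$.

A measurable function of the field is continuous in probability under Cameron--Martin shifts. So $\PP[A\cap A']\ge2p$ for some $p>0$ and all $\beta_j$ close to $b$.

The event $N\cup N'$ is certain. Otherwise a leaf segment traversing $T$ would meet one traversing $T'$. The two would be overlapping arcs of one leaf, so one of them would contain an endpoint of the other. This is impossible, because the endpoints lie on the short sides.

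The reflection preserves the law of $h$ and the event $A\cap A'$, and it exchanges $N$ and $N'$. Therefore $\PP[A\cap A'\cap N]\ge p$. $\Box$

\vskip3mm We now plant this event along a flow line started from the boundary. Fix $d_0\in(0,\kappa/8)$ with $d_0\lambda/\chi<\delta_0/2$, and assume $\delta_0<\pi/8$. Let
$$\beta_1\in[b,b+\delta_0/2],\qquad d\in(0,d_0],\qquad \beta_2=\beta_1+(d_0-d)\lambda/\chi .$$
Consider a chart in which the field plus $\beta_1\chi$ has boundary values
\begin{equation}\label{data}
-\lambda\mbox{ on }(-Y,0),\qquad\lambda\mbox{ on }(0,X),\qquad-\lambda+d\lambda\mbox{ elsewhere}.
\end{equation}
Let $\gamma$ be the flow line of angle $\beta_1$ from $0$. By (F2) it is an SLE$_\kappa(-d;-2+d)$.

Suppose $X+Y=1$ and $X\in[1/3,2/3]$. Place a Euclidean copy of $U$ around $f(100i)$, rotated by $\arg f'(100i)$ and of radius $r_0|f'(100i)|$. Here $r_0$ is a small constant chosen below. Fix a large constant $L_1$. In the chart, fix two disjoint thin routes.
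\begin{itemize}
\item The first goes north from $0$, through the lane $T_1$, and then vertically to height $L_1$.
\item The second goes through $T_2$, turns clockwise, and comes down to $(150,200)$. It stays in $\{50<|z|<250\}$.
\end{itemize}
The routes meet $U'$ only along the lanes. The lanes are distorted by $O(r_0)$, relative to their size, in the chart. We widen them slightly, so that the routes do not depend on $f$.

The {\it gate} $G$ is the event that the following three things happen:
\begin{itemize}
\item $\gamma$ follows the first route to its end;
\item the flow line $\gamma_2$ of angle $\beta_2$, started from a fixed point at the beginning of the second route, follows that route until it hits $(150,200)$;
\item $N$ occurs.
\end{itemize}

\begin{Lemma}\label{gate}
We have $\PP[G]\ge c$ once $\eps$ is small compared with $|f'(100i)|$. The constant $c>0$ does not depend on $f$, $X$, $\beta_1$ or $d$.
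\end{Lemma}
{\bf Proof.} By (F3) and scaling, the flow line from a point $y$ near $y_j$ merges with the one from $y_j$ within a small distance, with probability tending to $1$ as $y\to y_j$. So if $r_0$ is small, we may replace $y_j$ in Lemma \ref{sym} by the image of a point that is fixed in the chart, at the cost of replacing $p$ by $p/2$.

On the copy of $U$, after the rotation, the field is a zero-boundary GFF of $f(\HH)$ plus a uniformly bounded harmonic function. So by (F5), $\PP[A\cap N]\ge p'$ with $p'>0$ uniform. Here $A$ now refers to the fixed points and fixed lanes in the chart.

Let $\psi$ be a smooth function equal to $0$ on the first route and to $1$ on the second. Let $\til h$ be the field in the chart plus $\beta_1\chi+(\beta_2-\beta_1)\chi\psi$. All the flow lines involved are flow lines of $\til h$ of angle $0$. The boundary values of $\til h$ are $\mp\lambda$ on the two sides of $0$, and $-\lambda+d_0\lambda$ at the end of the second route. By (F5), the law of $\til h$ on the routes and near $T$ is uniformly equivalent to one fixed law. We may therefore work under that law, and treat $N$ as an arbitrary event determined by the field near $T$.

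Condition on the field in a fixed small neighbourhood of $T$, and on the two lines of the event $A$. On $A$, apply (F4) three times:
\begin{itemize}
\item steer $\gamma$ until it hits the line in $T_1$, before that line enters the neighbourhood; they merge, since the winding is zero;
\item steer the continuation of that line to height $L_1$;
\item steer the line in $T_2$ to $(150,200)$, which it can hit because $-2+d_0<\kappa/2-2$.
\end{itemize}
The conditional probability that all this succeeds is a random variable that does not depend on $N$ and is almost surely positive on $A$. Its integral over an event of probability at least $p'$ contained in $A$ is bounded below in terms of $p'$ alone. $\Box$

\section{Improving the Barrier}\label{improve}

We first bound the chance that a flow line comes back to where it started. Here is the last place where we need $\kappa$ to be small.

\begin{Lemma}\label{return}
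Let $\kappa$ be small. Let $\eta$ be a flow line from $0$ as in (F2), with force points in $[-S_0,S_0]$. Suppose the boundary values beyond the force points are within $\kappa\lambda$ of $-\lambda$. For $r\ge CS_0$ there are events $E_r$ such that:

(i) on $E_r$, $\eta$ does not enter $B(0,r/2)$ after leaving $B(0,2r)$;

(ii) for any $j$ distinct radii $r\ge CS_0$ that are powers of $8$, the probability that $E_r$ fails for all of them is at most $8^{-3j}$.
\end{Lemma}
{\bf Proof.} Consider the flow lines of angle $\pi/4$ from $-r$ and of angle $3\pi/4$ from $r$. Let $E_r$ be the event that they cross before leaving $\{r/2<|z|<2r\}$, and together separate $B(0,r/2)$ from $\infty$.

Suppose first that the boundary value is constant. Then the two lines are SLE$_\kappa(\rho^L;\rho^R)$ curves. As $\kappa\to0$, their hulls converge to those of the rays making angles $\pi/4$ and $3\pi/4$ with $\R$, and these rays cross at $ir$. The actual mean differs from the constant one, near each line, by a harmonic function of size $O(\kappa\lambda+\lambda S_0/r)$. So $\PP[E_r]$ is as close to $1$ as we like if $\kappa$ is small and $C=C(\kappa)$ is large. Lemma \ref{decouple} then gives (ii).

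By (F3), $\eta$ stays to the right of the first line and crosses the second at most once. So it cannot re-enter the triangle that they bound. This gives (i). $\Box$

\vskip3mm Return to the setting (\ref{data}), now with arbitrary initial values $X_0,Y_0>0$. Let $g_t$ be the Loewner maps of $\gamma$. Let $X_t$ and $Y_t$ be the distances from the driving function to the right and left force points. Put
$$S_t=X_t+Y_t,\qquad\zeta_t=X_t/S_t .$$
Then $X_t=0$ exactly when $\gamma(t)$ is on the positive axis, and $dS=2S\,dt/(XY)$. If $\gamma[0,t]$ has radius $r_t$ about $0$, then $r_t\le S_t\le S_0+4r_t$. Let $\sigma(R)$ be the time at which $S=R$.

Let $L$ be a large constant, and let $R_k=L^kS_0$. If $\zeta\in[1/3,2/3]$ at time $\sigma(2R_k)$, then the Loewner map at that time, centred and divided by $2R_k$, gives a chart as in Lemma \ref{gate}. Let $G_k$ be the gate in that chart. Otherwise let $G_k=\emptyset$. Given $\gamma$, the event $G_k$ is determined by the field in
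$$A_k=\{z\in\HH:80R_k<|z|<520R_k\}.$$
Finally, let
$$a=1-2d/\kappa,\qquad \mu=a(1-d/2).$$

\begin{Lemma}\label{arm}
There are $L$, $C$ and $c_*\in(0,1)$, not depending on $d$, $\beta_1$, the chart, $X_0$ or $Y_0$, such that for all $n$,
$$\limsup_{\eps\to0}\PP\big[X>0\mbox{ on }[0,\sigma(R_n)],\mbox{ and no }G_k\mbox{ with }k<n\mbox{ occurs}\big]\le CL^{-n(\mu+c_*)} .$$
\end{Lemma}
{\bf Proof.} {\it Step 1: conditioning to survive.} By \cite{SW}, $M=X^aS^{-da/2}=\zeta^aS^\mu$ is a local martingale until $X$ hits $0$. Weighting by $M$ gives the law $\QQ$ of an SLE$_\kappa(-d;\kappa-2-d)$, which does not hit $\R$.

Under $\QQ$, in the time $u=\log S$, It\^o's formula gives
$$d\zeta=\tfrac12\big((\kappa-d)(1-\zeta)-(2-d)\zeta\big)\,du+\sqrt{\kappa\zeta(1-\zeta)/2}\;dB_u .$$
This is a Jacobi diffusion whose invariant law is a Beta law with first parameter $2-2d/\kappa>7/4$. So, uniformly in the starting point and in $d$, two things hold. The chance that $\zeta\in[1/3,2/3]$ after time $\log2$ is bounded below. Also $\EE_\QQ\,\zeta^{-3/2}$ is bounded after time $1$.

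Let $\Pi$ be the conditional probability, under $\PP$ and given $\gamma[0,\sigma(R_n)]$, that no $G_k$ with $k<n$ occurs. For $n\ge1$, the probability in the lemma is
\begin{equation}\label{holder}
\EE_\QQ\big[\Pi\,M_0/M_{\sigma(R_n)}\big]\le CL^{-n\mu}\,\EE_\QQ[\Pi^3]^{1/3},
\end{equation}
by H\"older's inequality. Apply Lemma \ref{decouple} to the GFF in the complement of the curve and to the half-annuli $A_k$. We get
\begin{equation}\label{Pi}
\Pi\le\exp\Big(-\frac1{p_0}\sum_{k<n}q_k\Big),\qquad q_k=\PP\big[G_k\,\big|\,\gamma[0,\sigma(R_n)]\big].
\end{equation}
It remains to show that, under $\QQ$, a positive fraction of the $q_k$ are bounded below, except with exponentially small probability. For fixed $n$, the smallness of $\eps$ required in Lemma \ref{gate} holds at all stages with probability tending to $1$. So we ignore it.

\vskip2mm{\it Step 2: good stages.} Let $t_k$ be the time at which $\gamma$ completes or leaves the first route of $G_k$. Let $q_k^-=\PP[G_k|\gamma[0,t_k]]$, and let $V_k=B(0,2000R_k)$. Call $k$ {\it good} if $q_k^-\ge c_1$ and $\gamma[t_k,\sigma(R_{k+1})]$ avoids $V_k$. We claim that for a suitable $c_1>0$,
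\begin{equation}\label{good}
\QQ\big[k\mbox{ is good}\,\big|\,\gamma[0,\sigma(R_k)]\big]\ge c_2>0,
\end{equation}
where $c_1$ and $c_2$ do not depend on $L$, provided $L$ is large compared with $L_1$.

By Step 1, $\zeta\in[1/3,2/3]$ at time $\sigma(2R_k)$ with probability bounded below. Given this, Lemma \ref{gate} shows that $q_k^-\ge c_1$ with $\PP$-probability bounded below. On this event the route has been completed, so $M$ has decreased by at most a bounded factor. Thus the $\QQ$-probability is also bounded below.

If $L_1$ is large, the hull at time $t_k$ is close to a long vertical slit. In the normalized Loewner chart at that time, $\zeta$ is then close to $1/2$, and the image of $V_k$ lies very close to the two force points. The $\QQ$-curve is transient and does not hit $\R$, and its parameters range over a compact set. So we can fix $L_1$ such that it never visits the image of $V_k$ with probability at least $1/2$. This proves (\ref{good}).

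Goodness of $k$ is determined by time $\sigma(R_{k+1})$. So at least $c_2n/2$ of the first $n$ stages are good, except with probability $e^{-c_2n/8}$.

\vskip2mm{\it Step 3: spoiled stages.} Call $k$ {\it spoiled} if $\gamma$ enters $V_k$ after time $\sigma(R_{k+1})$. The $\QQ$-curve is itself a flow line of a GFF to which Lemma \ref{return} applies. If $k$ is spoiled, then $E_r$ fails for all $r$ between $CR_k$ and $R_{k+1}/C$. So any $j$ given stages are all spoiled with probability at most $(CL^{-3})^j$. Fix $L$ so large that more than $c_2n/4$ of the first $n$ stages are spoiled with probability at most $e^{-n}$.

\vskip2mm{\it Step 4: comparison.} Suppose $k$ is good and not spoiled. We show that $q_k\ge c_3>0$.

The complements of $\gamma[0,t_k]$ and $\gamma[0,\sigma(R_n)]$ agree in $V_k$. At time $t$, the conditional mean of the field is $-\chi\arg g_t'$ plus a bounded function. So the two conditional means differ by $\chi\arg F'\circ g_{t_k}$ plus a bounded function, where $F=g_{\sigma(R_n)}\circ g_{t_k}^{-1}$. This difference vanishes on the boundary inside $V_k$.

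On the image of each component of $(V_k\cap\HH)\sem\gamma$, the map $F$ extends by reflection across the real boundary arcs that come from inside $V_k$, and $F'>0$ on these arcs. From any point of $B(0,1000R_k)$, these arcs have harmonic measure bounded below. So the image of such a point is within a bounded hyperbolic distance of the arcs in the doubled domain. By the distortion theorem, $|\arg F'|\le C$ there.

Now (F5) compares the two conditional laws on $A_k$, and $q_k^-\ge c_1$ gives $q_k\ge c_3$.

\vskip2mm By Steps 2--4 and (\ref{Pi}), $\EE_\QQ[\Pi^3]\le Ce^{-cn}$. Together with (\ref{holder}), this proves the lemma. $\Box$

\begin{Theorem}\label{all}
If $\kappa$ is small enough, every $\beta\in(0,\pi/2]$ is a barrier angle.
\end{Theorem}
{\bf Proof.} Let $b$ be the infimum of the $b'>0$ such that all of $[b',\pi/2]$ consists of barrier angles. By Lemma \ref{initial}, $b\le\pi/8$. Suppose $b>0$, and use this $b$ in Section \ref{gates}.

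Since $\mu\to1$ as $d\to0$, there is $d_1\in(0,d_0]$ such that $\mu+c_*>1$ for all $d\le d_1$. Let
$$\delta=\min\{d_1\lambda/\chi,\ \delta_0,\ b\}/2,\qquad\beta_1=b+\delta .$$
We will show that every $\beta\in[b-\delta,b]$ is a barrier angle, which contradicts the definition of $b$. Put $d=(\beta_1-\beta)\chi/\lambda\in(0,d_1]$. Both $\beta_1$ and $\beta_2$ exceed $b$, so they are barrier angles.

Take a chart with boundary value $-\lambda-\beta\chi$. Fix a small $s$, and cover $[-R,R]$ by $O(R/s)$ intervals of length $s$. Translate one of them to $[s,2s]$. Let $E$ be the event that some leaf starts at height $s'$ above this interval, stays at height at least $s'$, and reaches height $1$. We claim that
\begin{equation}\label{box}
\limsup_{s'\to0}\,\limsup_{\eps\to0}\PP[E]\le Cs^{\mu+c_*}.
\end{equation}
Summing over the intervals and letting $s\to0$ then gives (\ref{B}).

Let $\gamma$ be the flow line of angle $\beta_1$ from $0$. The boundary values are those of (\ref{data}) with $X=Y=0$. Let $r_*=1/20$. For each $S=100\cdot2^js\le r_*$, $j\ge0$, restart the process in the Loewner chart at time $\sigma(S)$. Consider the gates of Lemma \ref{arm} for that restart, with $n=\lfloor\log_L(r_*/S)\rfloor$.

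Say that $\gamma$ {\it encloses} if it hits $[3s,\infty)$ before $\sigma(r_*)$, or if one of these finitely many gates occurs.

\vskip2mm{\it The chance of not enclosing.} On this event, take the least $S$ such that $X$ has no zero between $\sigma(S)$ and $\sigma(r_*)$. If $j\ge1$, then $\gamma$ touches $[0,3s]$ after time $\sigma(S/2)$. By Lemma \ref{return}, this has probability at most $C(s/S)^3$. Given the past at time $\sigma(S)$, Lemma \ref{arm} bounds the probability of the rest by $CS^{\mu+c_*}$. If there is no such $S$, then Lemma \ref{return} gives the bound $Cs^3$ directly. Since $\mu+c_*<2$, the total is at most
$$Cs^3+C\sum_S(s/S)^3S^{\mu+c_*}\le Cs^{\mu+c_*}.$$

\vskip2mm{\it Enclosing excludes $E$.} We show that the probability that $E$ occurs and $\gamma$ encloses tends to $0$, as $\eps\to0$ and then $s'\to0$.

If $\gamma$ hits $[3s,\infty)$ before $\sigma(r_*)$, let $O$ be its hull at that time, with no door. Otherwise a gate occurs. Join $\gamma$ to $\gamma_2$ by two crosscuts of the channel between them: $D$ just before they enter $T$, and $D'$ just after they leave it. Let $O$ be the closed region cut off from $\infty$ by $\gamma$ up to $D$, the door $D$, and $\gamma_2$ from $D$ to its landing point. That point lies beyond $3s$.

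In both cases $[0,3s]\subset O\subset B(0,1/2)$. Apart from the door and the real line, the outer boundary of $O$ consists of left sides of lines with barrier angles.

Suppose the leaf does not start in $O$. Then it starts near the left side of $\gamma$, close to a point where $\gamma$ touches $[s,2s]$. Its height in the chart of Lemma \ref{oneway} tends to $0$ with $s'$. By that lemma, with probability tending to $1$, it enters an arbitrarily thin neighbourhood of $\gamma$ before it moves away. So in every case the leaf visits an arbitrarily thin neighbourhood of $O$.

Now fix $s'$. The leaf stays above height $s'$, so we can apply trapping. In the first case there is no door, and the leaf cannot reach height $1$.

In the second case, its last exit from the neighbourhood of $O$ is near $D$. After that it cannot meet the part of $\gamma_2$ beyond $D$, which belongs to $\partial O$. By Lemma \ref{oneway}, it also cannot move a definite distance to the left of $\gamma$. So it stays close to the channel between $\gamma$ and $\gamma_2$ until it comes near $D'$. It therefore traverses $T$, contrary to the event $N$.

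This proves (\ref{box}). $\Box$

\section{Convergence}\label{conv}

{\bf Proof of Theorem \ref{main}.} We may assume $z=0$ and $\theta=0$. Fix $T$.

The law of $h$ modulo $2\pi\chi$ is preserved by translations and by the addition of constants. Measurable functions of $h$ are continuous in probability under these maps. So the flow line of angle $\beta$ from $y$ converges in probability to the one from $0$ as $y\to0$. The latter converges in probability to $\gamma$ as $\beta\to0$.

Fix a small $\beta>0$. Start flow lines $w^+$ and $w^-$, of angles $\beta$ and $-\beta$, from two points south of the origin, with $w^+$ initially on the right. By (F3) and (F4), with positive probability they cross and then pass the origin, $w^+$ on the left and $w^-$ on the right. By (F6), this happens at arbitrarily small scales.

So with probability close to $1$ it happens for one of finitely many pairs of starting points, all as close to $0$ as we like. Choosing first $\beta$ and then these points, we can also arrange that, with probability close to $1$, all these lines have initial segments uniformly close to $\gamma|_{[0,T]}$.

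Take such a pair. By (F3) the two lines do not cross again. Join the ends of their segments by a short door near $\gamma(T)$. Let $O$ consist of the two arcs from the crossing point to the door, the door, and the bounded components of their complement. Then $0\in O$. Since $\gamma$ is simple, $O$ lies in a small neighbourhood of $\gamma[0,T]$.

Away from the door, the outer boundary of $O$ consists of the left side of $w^+$ and the right side of $w^-$. By Theorem \ref{all}, trapping applies. The leaf $\eta_\eps$ leaves every compact set. So, with probability close to $1$, it stays in a small neighbourhood of $\gamma[0,T]$ until it comes close to $\gamma(T)$. Let $T_\eps$ be that time.

It remains to rule out backtracking. Condition on $\gamma$, and use a chart of its right side. By (F3), (F4) and (F6), every subarc of $\gamma$ is almost surely crossed from right to left by a flow line of angle $\pi/2$ started from a rational point. Choose finitely many such lines that divide $\gamma[0,T]$ into pieces of small diameter. Each of them cuts across a sufficiently thin neighbourhood of $\gamma$, with its right side facing forward along $\gamma$.

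Since $\pi/2$ is a barrier angle, the probability that a leaf in this neighbourhood passes one of them backwards by a definite distance tends to $0$. So $\eta_\eps|_{[0,T_\eps]}$ visits the neighbourhoods of the pieces in order, up to an error of one piece. Its distance from $\gamma|_{[0,T]}$ is therefore as small as we like, with probability as close to $1$ as we like, once $\eps$ is small. $\Box$

\vskip3mm\no{\bf Remark.} Apart from making the flow lines simple, we used the smallness of $\kappa$ only in Lemmas \ref{initial} and \ref{return}. The gain in Lemma \ref{arm} is not perturbative. For general $\kappa<4$, the estimate (\ref{theta}) no longer determines the direction of a leaf modulo $2\pi$. So a substitute for Lemma \ref{initial} would have to keep track of windings, and we have not carried this out.

\begin{thebibliography}{99}
\bibitem{AG} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. {\it J. Stat. Phys.} 63, 1991.
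\bibitem{ALS} J. Aru, T. Lupu and A. Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. {\it Comm. Math. Phys.} 375, 2020.
\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. {\it Adv. Math.} 280, 2015.
\bibitem{Dub} J. Dub\'edat. SLE and the free field: partition functions and couplings. {\it J. Amer. Math. Soc.} 22, 2009.
\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen. Fixed-point tile sets and their applications. {\it J. Comput. System Sci.} 78, 2012.
\bibitem{GM} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. {\it Invent. Math.} 223, 2021.
\bibitem{IG1} J. Miller and S. Sheffield. Imaginary geometry I: interacting SLEs. {\it Probab. Theory Related Fields} 164, 2016.
\bibitem{IG3} J. Miller and S. Sheffield. Imaginary geometry III: reversibility of SLE$_\kappa$ for $\kappa\in(4,8)$. {\it Ann. of Math.} 184, 2016.
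\bibitem{IG4} J. Miller and S. Sheffield. Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees. {\it Probab. Theory Related Fields} 169, 2017.
\bibitem{MW} J. Miller and H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. {\it Probab. Theory Related Fields} 167, 2017.
\bibitem{Sch} O. Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. {\it Israel J. Math.} 118, 2000.
\bibitem{SS1} O. Schramm and S. Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. {\it Acta Math.} 202, 2009.
\bibitem{SS2} O. Schramm and S. Sheffield. A contour line of the continuum Gaussian free field. {\it Probab. Theory Related Fields} 157, 2013.
\bibitem{SW} O. Schramm and D. B. Wilson. SLE coordinate changes. {\it New York J. Math.} 11, 2005.
\bibitem{She} S. Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. {\it Ann. Probab.} 44, 2016.
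\bibitem{Zhan} D. Zhan. Reversibility of chordal SLE. {\it Ann. Probab.} 36, 2008.
\end{thebibliography}
\end{document}
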